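\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amssymb}
\usepackage[letterpaper,hmargin=1.16in,top=1.00in,bottom=1.03in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
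\newcommand{\artanh}{\operatorname{artanh}}
\numberwithin{equation}{section}
\title[Stable minimal surfaces of bounded area]{Stable minimal surfaces of bounded area and unbounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
On every manifold of dimension at least $40$ we construct a smooth metric containing closed connected embedded strictly stable minimal surfaces of bounded area and unbounded genus. In higher codimension, area and Morse index therefore control neither topology nor total curvature. In particular, Zhang's genus bound for pseudoholomorphic curves has no analogue for stable surfaces, and the finiteness theorem of Chodosh, Ketover and Maximo does not extend to arbitrary codimension. The main ingredient is a complete stable minimal surface in $\R^{37}$ whose tangent cone at infinity consists of eighteen double planes through one line. We obtain it by deforming a canonical curve with surjective Wahl map. Small copies of this surface hold in place the branch points of eighteen doubled tori.
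\end{abstract}
\maketitle

\section{Introduction}
Do the area and the Morse index of a closed embedded minimal surface in a fixed closed manifold bound its genus? In dimension three they do. This theorem of Chodosh, Ketover and Maximo~\cite{CKM} refines the compactness theorem of Sharp~\cite{Sharp}, and was made quantitative by Song~\cite{Song} and Caniato~\cite{Caniato}. The converse bound, of the index by area and genus, holds in every codimension \cite{EM}. Zhang~\cite[Theorem~1.1]{Zhang} recently proved that the genus of a closed simple pseudoholomorphic curve is at most quadratic in its area. In an almost K\"ahler manifold such curves are calibrated, and they are the basic examples of stable surfaces in higher codimension. Theorem~\ref{thm:main} below shows that in general the answer is negative, already for index zero.

Our metrics have the form $e^\phi g_0$ near the surfaces, with $g_0$ flat. Write $\II$ and $H=\operatorname{tr}\II$ for the second fundamental form and mean curvature computed with $g_0$. The first variation of area along a normal field $s$ is $-\int\langle H-\nabla^\perp\phi,s\rangle e^\phi\,dA$. If $H=\nabla^\perp\phi$, the second variation is
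\begin{equation}\label{eq:Q}
 Q(s)=\int\bigl(|\nabla^\perp s|^2-|\langle\II,s\rangle|^2+\Hess\phi(s,s)\bigr)e^\phi\,dA .
\end{equation}
A minimal surface is \emph{stable} if $Q\ge0$ on compactly supported fields. A closed one is \emph{strictly stable} if $Q$ is positive definite.

\begin{theorem}\label{thm:main}
Every smooth manifold $M$ of dimension $n\ge40$ carries a smooth Riemannian metric $g$ and closed connected orientable embedded strictly stable minimal surfaces $\Sigma_i\subset(M,g)$ with
\[
 \sup_i\operatorname{Area}(\Sigma_i)<\infty,\qquad \operatorname{genus}(\Sigma_i)\longrightarrow\infty .
\]
The surfaces can be placed in any given ball, and $g$ can be prescribed outside that ball. They converge as varifolds to eighteen totally geodesic tori meeting along a circle, each with multiplicity two.
\end{theorem}

For a closed minimal surface in $(M,g)$, the Gauss equation and the Gauss--Bonnet theorem give $\int|\II_g|^2=2\int\operatorname{Sec}_g(T\Sigma)-4\pi\chi(\Sigma)$. Thus both estimates of \cite[Theorem~1.1]{Zhang} fail for stable surfaces.

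\begin{corollary}
Every closed manifold of dimension at least $40$ has a smooth metric for which no function of area and Morse index bounds the genus, or the integral of $|\II_g|^2$, of connected embedded minimal surfaces.
\end{corollary}

In codimension one, stable hypersurfaces cannot converge to distinct hyperplanes with a common axis \cite{SS,Wic}. The construction rests on the failure of this principle.

\begin{theorem}\label{thm:neck}
There is a complete connected properly embedded stable minimal surface in $\R^{37}$, of genus ten and finite total curvature, whose tangent cone at infinity consists of eighteen distinct planes through a common line, each with multiplicity two.
\end{theorem}

\begin{remark}[Scope]
We have not tried to minimize the dimension, and we make no claim for $4\le n\le39$. The metric is smooth but not real analytic. The surfaces are not claimed to minimize area in their homology classes.
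\end{remark}

A Scherk surface close to a double plane has arbitrarily many branch points over a segment, and bounded area. It is unstable because these points can slide. To prevent this, we take eighteen such surfaces along one circle and join their corresponding branch points by small copies of the surface in Theorem~\ref{thm:neck}, which we call the \emph{neck}. Sections~\ref{sec:energy} and~\ref{sec:neck} construct the neck so that its second variation vanishes only on translations. We then bend the eighteen underlying tori very slightly, so that they meet only at the necks. Translating a neck of size $\eps^2$ now has second variation of order $1/\log(1/\eps)$, which dominates the errors of the construction as $\eps\to0$. Sections~\ref{sec:scherk} and~\ref{sec:closed} build the closed surfaces, and Section~\ref{sec:stable} proves that they are stable. The bending can be arbitrarily small in $C^\infty$ however many necks there are. This allows Section~\ref{sec:one} to place all the surfaces in one metric.

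Surfaces with boundary, of bounded area and unbounded genus, were already known among area-minimizers; see the examples of Liu discussed by Lihn~\cite{Lihn}, who proves an interior bound for minimizers modulo two. Holomorphic curves in a ball also have no such bound, so Zhang's theorem shows that local examples do not decide the question for closed surfaces. The idea of obtaining stable nonholomorphic surfaces by deforming holomorphic curves is due to Arezzo, Micallef and Pirola~\cite{AM,AMP}. Our comparison of area and energy follows the viewpoint of Ejiri and Micallef~\cite{EM}, and the implicit function argument at a degenerate parameter follows that of Traizet~\cite{Traizet}. Simon~\cite{Simon} and Liu~\cite{Liu} used the flexibility of smooth metrics to prescribe singular sets of minimal submanifolds. The algebraic input is the theorem of Ciliberto, Harris and Miranda~\cite{CHM}: for a general curve $R$ of genus ten, the Wahl map $\Lambda^2H^0(K_R)\to H^0(K_R^3)$ is surjective.

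\section{Renormalized energy and the second variation}\label{sec:energy}
Let $R$ be a closed Riemann surface of genus at least two, and let $P=p_1+\dots+p_m$ be a reduced divisor. At each $p_k$ choose a function $w_k$ with a simple pole, identifying a punctured disk with a neighborhood of $\{|w|\ge r_0\}$. Write $R_\rho$ for the complement of the disks $|w_k|>\rho$. Let $\cT$ be the Teichm\"uller space of such data, with $w_k$ remembered modulo $O(1/w_k)$. Its tangent space is $H^1(T_R(-3P))$ and its cotangent space is $H^0(K_R^2(3P))$. Beltrami differentials supported in any open set span the tangent space. A neighborhood of any point of $\cT$ is therefore represented by a smooth family $J_\tau$ of complex structures on $R$ that vary only in the interior of $R_{r_0}$.

A dot denotes the complex bilinear extension of the Euclidean product. A \emph{polar datum} $D$ consists of vectors $a_k,b_k\in\C^n$ with $b_k\ne0$ and
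\[
 a_k\cdot a_k=a_k\cdot b_k=b_k\cdot b_k=0 .
\]
Put $F_k(w)=b_kw^2+a_kw$ and $\Phi_k=\re F_k$. A map $X\in H^1_{\rm loc}(R\setminus P,\R^n)$ is \emph{admissible} if $X-\Phi_k(w_k)$ is of class $H^1$ near each $p_k$. Define
\[
 \cE(X)=\lim_{\rho\to\infty}\Bigl[\frac12\int_{R_\rho}|dX|^2-\frac12\sum_k\int_{|w|<\rho}|d\Phi_k|^2
 -\sum_k\int_{|w_k|=\rho}(X-\Phi_k)\cdot\partial_\nu\Phi_k\Bigr].
\]
The limit exists because the bracket has derivative $\frac12\sum_k\int_{|w_k|=\rho}|d(X-\Phi_k)|^2$.

There is an admissible harmonic map $X_D$, unique up to a constant. To find it, cut off $\Phi_k$ in $r_0<|w_k|<2r_0$ and solve a Poisson equation on $R$. The source has integral zero since $\Phi_k$ has no flux. We normalize $X_D$ to vanish at a base point. Near $p_k$ we have $X_D=\re(F_k+K_k)$, with $K_k$ holomorphic for $|w|\ge r_0$ and at infinity. Integration by parts gives
\begin{gather}
 \cE(X)=\cE(X_D)+\frac12\int_R|d(X-X_D)|^2,\label{eq:pyth}\\
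 \cE_D:=\cE(X_D)=-\pi\sum_k\re\frac1{2\pi i}\oint_{|w|=r_0}K_k\cdot dF_k .\label{eq:residue}
\end{gather}
For fixed coordinates, \eqref{eq:residue} is a real quadratic form in $(F_k)$. By Green's identity, its derivative in a direction $(\dot F_k)$ is obtained by replacing $dF_k$ with $2\,d\dot F_k$.

\begin{lemma}\label{lem:hopf}
The number $\cE_D$ defines a smooth function on $\cT$. Its critical points are the points where $X_D$ is conformal.
\end{lemma}
\begin{proof}
If $\tilde w=w+O(1/w)$, then $\tilde F=F_k(\tilde w)$ differs from $F_k(w)$ by a function holomorphic at infinity. Thus $X_D$ is unchanged, and $\tilde K=K_k+F_k-\tilde F$. We have $F_k\cdot d\tilde F=\tilde F\cdot d\tilde F=0$ by isotropy, and $\oint K_k\cdot d(\tilde F-F_k)=0$. Hence \eqref{eq:residue} is unchanged. Smoothness follows by using the families $J_\tau$.

Near $p_k$ the Hopf differential $\partial X_D\cdot\partial X_D$ is $O(1/w)\,dw^2$, so it belongs to $H^0(K_R^2(3P))$. Since $X_D$ minimizes $\cE$, the derivative of $\cE_D$ along a Beltrami differential $\mu$ can be computed with the map held fixed. It is a fixed nonzero multiple of the real part of the pairing of $\mu$ with the Hopf differential.
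\end{proof}

By a \emph{nondegenerate minimum} we mean a critical point with positive definite Hessian.

\begin{proposition}\label{prop:criterion}
Suppose that $X=X_D$ is an immersion at a nondegenerate minimum of $\cE_D$. Then $X$ is a complete minimal surface of finite total curvature, and its normal bundle extends to $R$. Its second variation $Q_X$ is nonnegative on normal fields in $H^1(R)$. It vanishes only on fields $v^\perp$ with $v\in\R^n$ constant.
\end{proposition}
\begin{proof}
The map is minimal by Lemma~\ref{lem:hopf}. Since $2X_w=2b_kw+a_k+O(w^{-2})$, it is complete and its tangent plane extends smoothly over $P$. In particular $Q_X$ is continuous on $H^1(R)$.

Let $s$ be a smooth normal field with compact support in $R\setminus P$. Give $R$ the conformal structure induced by $X+ts$, and let $Y_t$ be the admissible harmonic map for this structure. The change of $\cE(X+ts)$ is then the change of area. Differentiating \eqref{eq:pyth} twice gives
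\begin{equation}\label{eq:second}
 Q_X(s)=\int_R|d(s-\dot Y)|^2+\Hess\cE_D([\mu_s],[\mu_s]).
\end{equation}
Here, in a holomorphic coordinate,
\begin{equation}\label{eq:linear}
 \mu_s=-\frac{s\cdot X_{\bar w\bar w}}{|X_w|^2},\qquad \dot Y_{w\bar w}=2\re\,(\mu_sX_w)_w .
\end{equation}
Near $p_k$ the normal part of $X_{ww}$ is $O(1/|w|)$, so $|\mu_s|\le C|w|^{-3}|s|$. Thus $s\mapsto\mu_s$ is bounded from $L^2(R)$ to the square integrable $(0,1)$-forms with values in $T_R(-3P)$. Also $\partial X$ is a bundle map $T_R(-3P)\to\C^n$. Hence $\dot Y\in H^1(R)/\R^n$ and $[\mu_s]$ depend continuously on $s$. Points have zero capacity, so \eqref{eq:second} extends to all normal $s\in H^1(R)$.

If $Q_X(s)=0$, then $s-\dot Y$ is constant and $\mu_s=\bar\partial\zeta$ for an $H^1$ section $\zeta$ of $T_R(-3P)$. The tangent field $2\re(\zeta X_w)$ solves the equation for $\dot Y$ in \eqref{eq:linear}. So $s$ differs from a tangent field by a constant vector $v$, and $s=v^\perp$.
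\end{proof}

\section{A stable neck with a common asymptotic line}\label{sec:neck}
We start from a holomorphic curve, where the energy has a manifold of minima. We then tilt its ends about a common line. A choice of $R$ near a nodal curve makes the energy of the tilt positive on this manifold.

\subsection{Smoothing a graph curve}
The prism over a $9$-gon is a trivalent graph with $18$ vertices and $27$ edges. It stays connected when a vertex is deleted. Take a projective line for each vertex and a node for each edge. This gives a stable curve $R^0$ of arithmetic genus ten, a graph curve in the sense of \cite{BE}. Residues identify sections of its dualizing sheaf with complex flows on the graph. Sections of the square of that sheaf are identified with $\C^{27}$ by their leading coefficients at the nodes.

Any three residues with sum zero at a vertex extend to a flow. A general section $\vartheta$ therefore has, at every vertex, three residues $r_e$ that span $\C$ over $\R$. Its zero divisor $P$ has one smooth point $p_k$ on each component. If $f\in H^0(\cO(P))$ is real at all nodes, the relations $\sum r_e=\sum f(e)r_e=0$ force its three values at each vertex to agree. Then $f$ is constant. The vectors $(\im f(e))_e$, for $f\in H^0(\cO(P))$, consequently form a subspace of $\R^{27}$ of dimension $19$, which contains the constant vectors. Choose $z_0\in H^0(\cO(2P))$, with a double pole at each $p_k$, such that $(\re z_0(e))_e$ and $(\im z_0(e))_e$ are independent modulo this subspace. Put
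\[
 \cZ=\bigl(\C z_0+H^0(\cO(P))\bigr)/\C .
\]
By construction,
\begin{equation}\label{eq:nodes}
 z\in\cZ\text{ is zero if $\im z$ takes the same value at all nodes.}
\end{equation}

Smooth the nodes by $\zeta\zeta'=t_e$, with $t/2\le|t_e|\le t$, and call the resulting curve $R$. The sections of the dualizing sheaf and of its square form vector bundles over the parameter space. Hence $\vartheta$, $P$, $z_0$ and $\cZ$ extend to this family. The circles $|\zeta|=|t_e|^{1/2}$ cut $R$ into pieces $R^{(k)}\ni p_k$.

Let $\sigma_0,\dots,\sigma_{18}$ be an orthonormal basis of $\R^{19}$. For $z\in\cZ$ put $X^z=(\re z)\sigma_0+(\im z)\sigma_k$ on $R^{(k)}$, and define a real quadratic form by
\begin{equation}\label{eq:q}
 \mathfrak q(z)=\min_h\sum_k\Bigl(\frac12\int_{R^{(k)}}|dh|^2+\int_{\partial R^{(k)}}h\cdot\partial_\nu X^z\Bigr).
\end{equation}
Here $h$ is of class $H^1$ on each piece, and $X^z+h$ has no jump across the circles. The flux of $X^z$ through each circle is zero, since $z$ is single valued. Thus adding a constant to $z$ does not change \eqref{eq:q}.

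\begin{lemma}\label{lem:positive}
For small $t$, the form $\mathfrak q$ is positive definite on $\cZ$.
\end{lemma}
\begin{proof}
Otherwise there are $t\to0$ and functions $z_t$ with $\mathfrak q(z_t)\le0$ that converge to a nonconstant $z$ on $R^0$. Let $h$ be the minimizer for $z_t$. The functions $z_t$ are holomorphic and uniformly bounded on the smoothing annuli. On the middle circles, therefore, $z_t=z(e)+o(1)$ and $|\zeta\partial_\zeta z_t|\le Ct^{1/2}$. Because the flux vanishes, we may subtract the mean of $h$ in each boundary integral in \eqref{eq:q}. The trace inequality on a cylinder of unit length bounds these integrals by $Ct^{1/2}\|dh\|_2$. Hence $\|dh\|_2\le Ct^{1/2}$.

Conformally, $R^{(k)}$ is a fixed surface with three cylinders of length $O(\log(1/t))$ attached. The means of $h$ on its three boundary circles thus differ by at most $C(\log(1/t))^{1/2}\|dh\|_2=o(1)$. Let $c_k$ be one of these means. For an edge $e$ from $k$ to $l$, the jump condition gives
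\[
 c_k-c_l=-\im z(e)\,(\sigma_k-\sigma_l)+o(1).
\]
Fix a vertex $j$. The graph stays connected without $j$, so the numbers $c_l\cdot\sigma_j$ with $l\ne j$ agree up to $o(1)$. It follows that $\im z(e)$ is the same for the three edges at $j$. This holds for every $j$ and contradicts \eqref{eq:nodes}.
\end{proof}

The smoothings fill an open subset of moduli space. By \cite{CHM} we can fix one that satisfies Lemma~\ref{lem:positive}, has surjective Wahl map, and is neither hyperelliptic nor trigonal. Let $N_R$ be its normal bundle in the canonical embedding $R\subset\mathbb P^9$. We need the standard consequence
\begin{equation}\label{eq:wahl}
 h^0(N_R\otimes K_R^{-1})\le10 .
\end{equation}
Indeed, surjectivity of the Wahl map and the conormal sequence embed $H^1(N_R^*\otimes K_R^2)$ in $H^1(\Omega_{\mathbb P^9}|_R\otimes K_R^2)$. The latter space has dimension ten by the Euler sequence and Noether's theorem. Serre duality gives \eqref{eq:wahl}.

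\subsection{The holomorphic minima}
Choose a basis $1,u_1,\dots,u_9$ of $H^0(\cO(P))$. Then $u:R\setminus P\to W=\C^9$ is the affine part of the canonical embedding. Regard $W$ as a real Euclidean space and put $w_k=z_0^{1/2}$. Near $p_k$,
\[
 u=\re(a_kw+c_k+d_kw^{-1}+\cdots),\qquad a_k,c_k,d_k\in W^{1,0}\subset W\otimes\C .
\]
The planes $\Pi_k=\{\re(a_kw)\}$ meet pairwise only at zero, because the $p_k$ are distinct points at infinity. Since $h^0(\cO(3p_1))=1$, the canonical curve has no flex at $p_1$. Thus $a_1$ and $d_1$ are linearly independent.

Write $\bc=(1,-i)$, so that $\re(\bc\zeta)=\zeta$ in $\R^2=\C$. Let $D_0$ be the polar datum $(a_k,\bc)$ in $\C\oplus W$. For $\lambda\in\C^*$ and $f\in H^0(\cO(P))/\C$, put
\[
 z=\lambda^2z_0+f,\qquad \tilde w_k=z^{1/2}=\lambda w_k+O(1).
\]
The coordinates $\tilde w_k$ modulo $O(1/w_k)$ determine $\lambda$ and the polar part of $f$. They define a submanifold $Z\subset\cT$ of complex dimension ten. At its points the harmonic map for $D_0$ is the holomorphic map $(z,\lambda u)$.

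\begin{lemma}\label{lem:bott}
The function $\cE_{D_0}$ is nonnegative and vanishes on $Z$. Along $Z$ the kernel of its Hessian is $TZ$.
\end{lemma}
\begin{proof}
The energy density of $X=X_{D_0}$ is the pullback of the K\"ahler form plus a positive multiple of $|\bar\partial X|^2$. The maps $\Phi_k$ are holomorphic. By Stokes' theorem, the integral of the K\"ahler form over $R_\rho$ cancels the two subtracted terms in $\cE$, up to $o(1)$. So $\cE_{D_0}$ is a positive multiple of $\int|\bar\partial X|^2$.

If $[\mu]$ lies in the kernel of the Hessian, the first variation of $\bar\partial X$ vanishes. Thus $\mu\,(dz,du)$ is $\bar\partial$-exact. Consider the exact sequences of vector bundles
\[
 0\to T_R(-3P)\xrightarrow{(dz,du)}\cO^{10}\to\mathcal N\to0,\qquad
 0\to T_R(-2P)\xrightarrow{du}\cO^{9}\to\mathcal N'\to0 .
\]
The first shows that $[\mu]$ lies in a subspace isomorphic to $H^0(\mathcal N)/\C^{10}$. The fiber of $N_R\otimes K_R^{-1}$ is the quotient of $\C^{10}$ by the cone over the tangent line. No tangent line lies in the hyperplane at infinity, since $P$ is reduced. Hence $\mathcal N'\cong N_R\otimes K_R^{-1}$. Projection gives a surjection $\mathcal N\to\mathcal N'$, whose kernel is a line bundle of degree $18$. On a curve of genus ten such a bundle has at most ten independent sections. By \eqref{eq:wahl}, $h^0(\mathcal N)\le20$. The kernel of the Hessian contains $TZ$ and therefore equals it.
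\end{proof}

\subsection{Tilting the ends}
We will use the following embedding criterion twice.

\begin{lemma}\label{lem:embed}
Let $a_k\in W\otimes\C$ be nonzero isotropic vectors whose planes $\Pi_k$ meet pairwise only at zero. There is $c>0$ with the following property. Suppose that maps $u^i:R_{\rho_i}\to W$, with $\rho_i\to\infty$ or $\rho_i=\infty$, converge in $C^1_{\rm loc}$ to an embedding of $R\setminus P$. Suppose also that $|d(u^i-\re(a_kw))|\le c$ for $\rho_0\le|w_k|\le\rho_i$, with $\rho_0$ fixed. Then $u^i$ is an embedding for large $i$.
\end{lemma}
\begin{proof}
On each annulus $u^i-\re(a_kw)$ has Lipschitz constant at most $2c$, so the annulus is embedded. Beyond a fixed radius its image lies in a narrow cone about $\Pi_k$, and $|u^i|$ is comparable to $|w|$. These cones meet only at zero. Two distinct points with the same image must therefore lie in a fixed compact set, where the convergence excludes them.
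\end{proof}

\begin{proposition}\label{prop:neck}
There are a Euclidean space $\R\be\oplus V\oplus W$ with $|\be|=1$, a basis $\nu_1,\dots,\nu_{18}$ of $V$ consisting of unit vectors, and a polar datum
\[
 a_k\in W\otimes\C,\qquad b_k=\be-i\nu_k,
\]
whose energy has a nondegenerate minimum. The planes $\Pi_k$ meet pairwise only at zero. At this minimum the $W$-component of the harmonic map is a proper embedding.
\end{proposition}
\begin{proof}
Since $a_1\wedge d_1\ne0$, there is $\Xi\in\mathfrak{so}(W)$ with $\gamma=d_1\cdot\Xi a_1\ne0$. Define $D_\theta$ in $\C\oplus\R^{19}\oplus W$ by replacing $a_1$ with $\exp(\theta^2\Xi)a_1$ and taking $b_k=\bc+\theta(\sigma_0-i\sigma_k)$. Energy is additive over orthogonal factors, so $\cE_{D_\theta}$ is a smooth function of $\theta^2$. Write
\[
 \cE_{D_\theta}=\cE_{D_0}+\theta^2\cE'+O(\theta^4).
\]

We compute $\cE'$ on $Z$. The function $z$ maps the region $|z|\le\rho^2$ onto a disk with degree $36$. Thus the piecewise map $X^z$ has the same energy on this region as the eighteen model maps on $|w|\le\rho$. Integration by parts shows that the factor $\R^{19}$ contributes $\mathfrak q(z)$. In the expansion of $\lambda u$ at $p_1$, the coefficient of $\tilde w^{-1}$ is $\lambda^2d_1$ modulo $a_1$. Since $a_1\cdot\Xi a_1=0$, the derivative of \eqref{eq:residue} gives
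\[
 \cE'|_Z=\mathfrak q(\lambda^2z_0+f)-2\pi\re(\gamma\lambda^2).
\]
On the vector space $\cZ$ this is a positive definite quadratic form plus a nonzero linear form. Its minimum is nondegenerate and negative. In particular $\lambda^2\ne0$ there, and it gives a nondegenerate minimum $\tau_*$ of $\cE'|_Z$.

Take coordinates $(x,y)$ at $\tau_*$ with $Z=\{y=0\}$. By Lemma~\ref{lem:bott}, the equation $\partial_y\cE_{D_\theta}=0$ has a solution $y=O(\theta^2)$, along which the Hessian in $y$ is positive. The restriction of $\cE_{D_\theta}$ to this graph is $\theta^2\cE'(x,0)+O(\theta^4)$ in $C^2$. Hence $\cE_{D_\theta}$ has a nondegenerate minimum tending to $\tau_*$ as $\theta\to0$. The $W$-components of the harmonic maps converge to $\lambda u$, and their derivatives on the ends are $a_k+O(\theta^2)+O(w^{-2})$. By Lemma~\ref{lem:embed} they are proper embeddings for small $\theta$.

Fix such a $\theta>0$. Then $b_k=(1+\theta^2)^{1/2}(\be-i\nu_k)$, where $\be$ is a unit vector and the $\nu_k$ are linearly independent unit vectors orthogonal to it. The components of the harmonic map orthogonal to $\be$, the $\nu_k$ and $W$ are bounded, hence constant. Divide the datum by $(1+\theta^2)^{1/2}$.
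\end{proof}

Propositions~\ref{prop:criterion} and~\ref{prop:neck} prove Theorem~\ref{thm:neck}, since the $k$th end has leading term $\re(b_kw^2)$. From now on $R,w_k,a_k,b_k$ refer to this minimum.

\section{Matching the neck with Scherk sheets}\label{sec:scherk}
We work in $\R^{39}=\R\be\oplus V\oplus\C\oplus W$. The new factor $\C$ is used to bend the sheets.

\subsection{The sheets}
Let $z=x+iy$ be a coordinate on the plane. The curve $q^2=1-e^{2iz}$ is a double cover branched over $\pi\mathbb Z$. Put $\tilde q=ie^{-iz}q$, so that $\tilde q^2=1-e^{-2iz}$. The functions
\[
 h_+=\re\artanh q,\qquad h_-=\re\artanh\tilde q
\]
are single valued and harmonic on this curve, and are odd under its involution $\iota$. The function $h_+$ vanishes exactly over the vertical rays going down from $\pi\mathbb Z$, and $h_-$ exactly over those going up. Their only common zeros are the branch points. On a suitable branch,
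\begin{equation}\label{eq:asymptotic}
 h_\pm=|y|+\log2+O(e^{-|y|}),\qquad h_\mp=O(e^{-|y|})\qquad\text{as }y\to\pm\infty,
\end{equation}
with the same bounds for all derivatives of the errors. Also
\begin{equation}\label{eq:null}
 (d\artanh q)^2+(d\artanh\tilde q)^2=-(q^{-2}+\tilde q^{-2})\,dz^2=-dz^2 .
\end{equation}

Write $a_k=(1-i)(A_k+iB_k)$. The vectors $A_k,B_k\in W$ are orthogonal and have equal length. For real parameters $(\eps,\alpha,\kappa)$ near $(0,\one,0)$, where $\one=(1,\dots,1)\in\R^{18}$, put $\varrho_k=(1-\eps^2\alpha_k^2|A_k|^2)^{1/2}$ and
\begin{equation}\label{eq:sheet}
 Y_k=x\be+\varrho_ky\,\nu_k+k\kappa\sin z+\eps\alpha_k(h_+A_k+h_-B_k).
\end{equation}
The term $k\kappa\sin z$ lies in the factor $\C$. This version of Scherk's singly periodic surface is harmonic, and it is conformal by \eqref{eq:null}. All eighteen sheets are preserved by translation by $2\pi\be$. They are also preserved by the reflection $x\mapsto\pi-x$ combined with conjugation on $\C$, since $z\mapsto\pi-\bar z$ lifts to a map conjugating both $q$ and $\tilde q$. These isometries act transitively on the branch points.

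Near the origin write $z=\omega^2$, with $q=(1-i)\omega+O(\omega^3)$. On a fixed disk $|\omega|\le\delta_0$ we have $Y_k=\re(G_k+\eps\alpha_kO_k)$, where
\begin{align*}
 G_k&=(\be-i\varrho_k\nu_k)\omega^2+k\kappa\,\bc\sin\omega^2,\\
 O_k&=A_k\artanh q+B_k\artanh\tilde q=a_k\omega+O(\omega^3).
\end{align*}
For $\eps=0$ the tangent plane of the image at the origin is $P_k=\{x\be+y\nu_k+k\kappa z\}$. Note that
\begin{equation}\label{eq:pin}
 P_1\cap P_2=\{0\}\qquad\text{if }\kappa\ne0 .
\end{equation}

\subsection{An exact solution near a branch point}
On the ends of the neck we use both $w$ and $\omega=\eps w$.

\begin{proposition}\label{prop:match}
There are $0<\delta<1/2$ and a neighborhood of $(0,\one,0)$ in which, for $\eps>0$, there are minimal embeddings $X=X_{\eps,\alpha,\kappa}:R_{2\delta/\eps}\to\R^{39}$, conformal in $w$ on the ends, with the following properties.
\begin{enumerate}
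\item On compact subsets of $R\setminus P$ the family is smooth up to $\eps=0$. The limit $X_{0,\alpha,\kappa}$ satisfies the hypotheses of Proposition~\ref{prop:criterion}.
\item On the $k$th end, $\eps^2X=Y_k(\omega)+\eps^2\Theta_k$. Here $\Theta_k$ is a smooth function of $(\eps,\alpha,\kappa,\omega,1/w)$, invariant under $(\eps,\omega)\mapsto(-\eps,-\omega)$.
\item On that end the tangent plane is a smooth function of the same variables. It equals $P_k$ when $\eps=\omega=1/w=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the Banach algebra of power series converging absolutely on $|\omega|\le\delta_0$. The unknowns are $\tau\in\cT$ and $T_1,\dots,T_{18}\in\mathcal A$. Define $\hat F_k$ by $\hat F_k(0)=0$ and
\[
 \hat F_k'=G_k'+\eps\alpha_kO_k'+\eps^2\,\bar b_k\frac{T_k-T_k(0)}{\omega}+\eps\,\bar a_kT_k(0).
\]
Conformality of $Y_k$, isotropy of $a_k$ and $b_k$, and orthogonality of the factors give
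\[
 \hat F_k'\cdot\hat F_k'=2\eps^2\Lambda_kT_k,\qquad
 \Lambda_kT=2(1+\varrho_k)\bigl(T-T(0)\bigr)+\alpha_kT(0)\,\bar a_k\cdot O_k' .
\]
The operator $\Lambda_k$ is invertible on $\mathcal A$, since $\bar a_k\cdot O_k'(0)=|a_k|^2$.

Put $F_k(w)=\eps^{-2}\hat F_k(\eps w)$. Its restriction to $|w|\le2r_0$ is smooth in all the variables, and at $\eps=0$ it equals
\[
 (b_k+k\kappa\bc)w^2+\bigl(\alpha_ka_k+T_k(0)\bar a_k\bigr)w .
\]
The Poisson equation in Section~\ref{sec:energy} involves only this restriction. It gives a $J_\tau$-harmonic map $X$, equal to $\re(F_k+K_k)$ for $r_0\le|w_k|\le\delta_0/|\eps|$. The function $K_k$ is holomorphic at infinity and smooth in all the variables. Write $K_k'=\sum_{j\ge2}K_{k,j}w^{-j}$, where $|K_{k,j}|\le Cr_0^j$.

Let $[\,\cdot\,]_+$ denote the part of a Laurent series with nonnegative exponents. For $\eps\ne0$, the Hopf differential on the $k$th end has only negative powers of $w$ if and only if
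\begin{equation}\label{eq:ift}
 \Lambda_kT_k+\sum_{j\ge2}\eps^{j-1}\bigl[\omega^{-j}K_{k,j}\cdot\hat F_k'\bigr]_+=0 .
\end{equation}
The series defines a smooth $\mathcal A$-valued function for $|\eps|$ small, including $\eps=0$. As a second equation we require that the Hopf differential pair to zero with all the variations $\partial J_\tau/\partial\tau$. At $\eps=0$, equation~\eqref{eq:ift} reads $\Lambda_kT_k=0$. At $\eps=0$ and $T=0$ the second equation is $d\cE_D=0$ for the datum $(\alpha_ka_k,b_k+k\kappa\bc)$. The linearization in $(T,\tau)$ at the neck is therefore triangular and invertible.

The implicit function theorem gives a smooth solution $(T,\tau)$, with $T=O(\eps)$. By \eqref{eq:ift} the Hopf differential extends to an element of $H^0(K_R^2(3P))$. By the second equation this element is zero. Thus $X$ is conformal and harmonic. Nondegenerate minima and the immersion property persist under small changes of the datum, which proves (1).

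Replacing $\eps$ by $-\eps$ and $T_k(\omega)$ by $T_k(-\omega)$ leaves $F_k(w)$ unchanged. By uniqueness the solution has this symmetry. Together with $T=O(\eps)$, this proves (2). The tangent plane is spanned by the real and imaginary parts of
\[
 \frac{F_k'+K_k'}{w}=\frac{G_k'(\omega)}{\omega}
 +\frac1w\Bigl(\alpha_kO_k'(\omega)+\bar a_kT_k(0)+\eps\bar b_k\frac{T_k-T_k(0)}{\omega}+K_k'(w)\Bigr).
\]
At $\eps=\omega=0$ this vector is isotropic and nonzero for all $|w|\ge r_0$, including infinity. This proves (3) for small $\delta$. Finally, the $W$-component of $F_k'+K_k'$ is $\alpha_ka_k+O(\delta^2+|\eps|+|w|^{-2})$. Lemma~\ref{lem:embed} gives embeddedness after shrinking $\delta$ and the neighborhood.
\end{proof}

\section{Closed surfaces and their metrics}\label{sec:closed}
\subsection{Eighteen doubled tori}
For large $\ell$ there is a smooth function $\varphi$ on $[0,\ell]$, positive in the interior, with
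\[
 \varphi=y\ \text{ on }[0,4],\qquad \varphi=\ell-y\ \text{ on }[\ell-4,\ell],\qquad \varphi''/\varphi\ge-1/8 .
\]
Fix $\ell$ and $\varphi$. Fix also a nonzero smooth function $\eta(y)\ge0$ supported in $(4,\ell-4)$.

Attach eighteen thin flat tubes to the ball of radius $3$ in $V\oplus\C$, so that the diameter in the direction $\nu_k$ closes up to a geodesic $\gamma_k$ of length $\ell$ with trivial holonomy. The result is an open flat orientable handlebody $\mathcal H$. Let $y\in\R/\ell\mathbb Z$ be arclength on $\gamma_k$ from the origin, and let $x\in S^1=\R/2\pi\mathbb Z$. Let $(M_0,g_0)$ be the total space of a flat Euclidean bundle with fiber $W$ over $S^1\times\mathcal H$. We take its holonomy around $S^1$ to be $-1$, and its holonomy around $\gamma_k$ to be an element of $SO(W)$ carrying $A_k$ to $B_k$. We can deform the latter elements to the identity and then do the same with $-1\in SO(W)$. So the bundle is smoothly trivial, and $M_0$ is diffeomorphic to an open subset of $\R^{39}$.

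The tori $S_k=S^1\times\gamma_k$ meet along the circle $y=0$. Extend $A_k$ by parallel transport over $0<y<\ell$, and put $U_\infty=\pm\varphi(y)A_k$. This two-valued field equals $\pm yA_k$ just above the circle and $\pm|y|B_k$ just below it.

Let $N$ be a large integer and set $\kappa=e^{-N^2}$. Choose a cutoff $\chi(y)$ equal to one for $|y|\le1$ and supported in $|y|<2$. Define
\begin{equation}\label{eq:doubled}
 Y_{\eps,\alpha}=\chi\,N^{-1}Y_k(Nz)+(1-\chi)\bigl(x\be+\gamma_k(y)+\eps\alpha_kU_\infty\bigr),
\end{equation}
with the signs matched by \eqref{eq:asymptotic}. The sheets \eqref{eq:sheet} are periodic and invariant under $-1$ on $W$. Hence \eqref{eq:doubled} defines a map $\hat S_k\to M_0$, where $\hat S_k$ is a double cover of $S_k$ branched at the $2N$ points $z=\pi j/N$. Write $\hat S=\bigsqcup_k\hat S_k$.

At $\eps=0$ we obtain a double cover $Y_0$ of embedded tori $S_{k,N}$. Because of the bending term, distinct tori meet only at the $2N$ branch points. On $\hat S_k$ we have $\partial_\eps Y_{\eps,\alpha}|_{\eps=0}=\alpha_kU$. The field $U$ is odd and $W$-valued, and vanishes only at the branch points. On the \emph{outer region} $1/2\le y\le\ell-1/2$, the family \eqref{eq:doubled} converges smoothly in all its variables as $N\to\infty$, and $U\to U_\infty$.

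\subsection{The background metric}
Let $\cV_\infty$ be the symmetric endomorphism of $W$ over $S_k$ equal to $\varphi''/\varphi$ on $\R A_k$ and to $\eta$ on $A_k^\perp$. With $\Delta$ the Laplacian of $S_{k,N}$, put $r=\Delta U-\cV_\infty U$ and
\[
 \cV_N=\cV_\infty+\frac{r\otimes U+U\otimes r}{|U|^2}-\frac{\langle r,U\rangle}{|U|^4}\,U\otimes U .
\]
This endomorphism descends to $S_{k,N}$, vanishes for $|y|\le1$, and satisfies $\Delta U=\cV_NU$. It converges smoothly to $\cV_\infty$. The mean curvature $H_N$ of $S_{k,N}$ also vanishes for $|y|\le1$, and it converges smoothly to zero.

Near the outer region of $S_{k,N}$ use Fermi coordinates $(z,\bn,u)$, where $\bn$ is normal to the torus in $S^1\times\mathcal H$ and $u\in W$. For a constant $\beta>0$ define
\begin{equation}\label{eq:background}
 \phi_N=\langle H_N,\bn\rangle+\tfrac12\eta|\bn|^2+\tfrac12\langle\cV_Nu,u\rangle+\beta\eta|u|^4 .
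\end{equation}
Extend it to $M_0$ by fixed cutoffs in $(\bn,u)$, with disjoint supports for the different tori. We will choose $\beta$ independently of $N$ in Section~\ref{sec:stable}. Then $\phi_N$ converges smoothly to a function $\phi_\infty$, which vanishes to second order on every $S_k$.

The tori $S_{k,N}$ are minimal for $e^{\phi_N}g_0$. Let $Q_0$ be the form \eqref{eq:Q} for $Y_0$, on normal fields in $H^1(\hat S)$. It does not depend on $\beta$. Write $s^{\rm ev}$ for the $\iota$-invariant part of a field, regarded as a field on the tori.

\begin{lemma}\label{lem:base}
For large $N$, the form $Q_0$ is nonnegative, and its kernel is spanned by the eighteen fields $U|_{\hat S_k}$. There is $c_0>0$ independent of $N$ such that $Q_0(s)\ge c_0\|s^{\rm ev}\|_{H^1}^2$.
\end{lemma}
\begin{proof}
The form splits over the tori, over the components $\bn$ and $u$, and over even and odd fields. On $\bn$ it equals $\int|\nabla^\perp\bn|^2+(\eta-o(1))|\bn|^2$ as $N\to\infty$. The operator $-\Delta+\eta$ is positive on the torus. Kato's inequality for the function $(|\bn|^2+|\bn\circ\iota|^2)^{1/2}$ therefore gives uniform coercivity.

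On $u$ the form is $\int|\nabla u|^2+\langle\cV_Nu,u\rangle$. An even field is antiperiodic in $x$ in a parallel frame. Thus $\int|\partial_xu|^2\ge\frac14\int|u|^2$ in the flat metric. Since $\cV_N\ge-\frac18-o(1)$, this case is uniformly coercive too.

It remains to treat odd $u$. The field $U$ is in the kernel. Suppose that, along a sequence $N\to\infty$, there are odd fields $u_N$ on $\hat S_k$ with unit $L^2$ norm, orthogonal to $U$, and with $Q_0(u_N)\le0$. Their Dirichlet integrals are bounded. Over each rectangle $|x-\pi j/N|\le\pi/2N$, $|y|\le1/N$, the double cover is connected and $u_N$ has mean zero. The rescaled Poincar\'e inequality gives
\[
 \int_{|y|\le1/N}|u_N|^2\le CN^{-2}.
\]
On the cylinder $0<y<\ell$, the sign of the cover cancels the holonomy $-1$. So $u_N$ is an ordinary $W$-valued function there. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a nonzero function $u$. The last estimate shows that $u$ has zero boundary values. Moreover $u$ is orthogonal to $\varphi A_k$, and $\int|\nabla u|^2+\langle\cV_\infty u,u\rangle\le0$. But $\varphi$ is a positive Dirichlet solution for $-\Delta+\varphi''/\varphi$, and $\eta\ge0$. Hence this form is nonnegative on $H_0^1$, with kernel spanned by $\varphi A_k$. This is a contradiction.
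\end{proof}

\subsection{Insertion of the necks}
At the branch point $z=0$, replace $Y_k(\omega)$ on $\delta/2\le|\omega|\le\delta$ by $Y_k(\omega)+\eps^2\chi_0(|\omega|)\Theta_k$. Here $\chi_0$ is a fixed cutoff, equal to one near $\delta/2$ and zero near $\delta$. Replace the eighteen disks $|\omega|\le\delta/2$ by the surface $\eps^2X(R_{\delta/2\eps})$ of Proposition~\ref{prop:match}. Move this construction to the other branch points by the symmetries of \eqref{eq:sheet}, and rescale by $1/N$. This turns \eqref{eq:doubled} into a closed connected surface $\Sigma_{\eps,\alpha}$. We keep the notation $Y_{\eps,\alpha}$ for its parametrization.

For fixed $N$ and small $\eps>0$ this surface is embedded. Near the branch points this is Proposition~\ref{prop:match}. Elsewhere the tori are disjoint and $U\ne0$. The surface is orientable, because each reflection reverses the orientation of all eighteen ends of a neck together. Each $\hat S_k$ has Euler characteristic $-2N$ and loses $2N$ disks. Each neck has Euler characteristic $-36$. Therefore
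\begin{equation}\label{eq:genus}
 \chi(\Sigma_{\eps,\alpha})=-144N,\qquad \operatorname{genus}(\Sigma_{\eps,\alpha})=72N+1 .
\end{equation}
By Proposition~\ref{prop:match}(1) and (2), the surfaces converge as varifolds to $2\sum_kS_{k,N}$ as $\eps\to0$.

\subsection{Correction of the metric}
Let $\Omega\subset\hat S$ be the complement of the closed disks $|\omega|\le\delta/4$. Call a family of maps or fields on $\Omega$ \emph{symmetric} if it is smooth in the parameters, including at $\eps=0$, and is invariant under $(\eps,p)\mapsto(-\eps,\iota p)$. The family $Y_{\eps,\alpha}$ is symmetric, and
\begin{equation}\label{eq:expansion}
 Y_{\eps,\alpha}=Y_0+\eps\alpha_kU+O(\eps^2)\qquad\text{on }\Omega\cap\hat S_k .
\end{equation}
The next lemma prescribes a normal gradient on both sheets, with no loss from their small separation.

\begin{lemma}\label{lem:correct}
Let $E_\eps$ be a symmetric family of normal fields along $Y_{\eps,\one}$, supported in a compact subset of $\Omega$. There is a smooth family of functions $\psi_\eps=\psi_{-\eps}$ on $M_0$ with $\nabla^\perp\psi_\eps=E_\eps$ along $Y_{\eps,\one}$ for small $\eps$. Its support can be placed in any neighborhood of the image of that compact set under $Y_0$.
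\end{lemma}
\begin{proof}
The equation is linear. By a partition of unity we may work over a small disk in one torus, in flat coordinates on $M_0$. Lift the disk to $\Omega$ and complete $U$ to a normal frame $U,n_2,\dots,n_{37}$ of $Y_0$. Writing $Y_\eps=Y_{\eps,\one}$, use the coordinates
\[
 (p,t)\longmapsto\frac{Y_\eps(p)+Y_{-\eps}(p)}2+t_1\frac{Y_\eps(p)-Y_{-\eps}(p)}{2\eps}+\sum_{j>1}t_jn_j(p).
\]
They are smooth and even in $\eps$, and the two sheets are $t=(\pm\eps,0,\dots,0)$. A normal field is determined by its products with the vectors $\partial_{t_j}$. For $E_\eps$ these products are $l_j\pm\eps m_j$ on the two sheets, where $l_j$ and $m_j$ are smooth in $(\eps,p)$ and even in $\eps$. The function
\[
 \psi'=l_1t_1+\tfrac12m_1t_1^2+\sum_{j>1}(l_j+m_jt_1)t_j
\]
has these $t$-derivatives on the sheets. Its derivative along the sheets is $O(\eps)$, and so is the tangential part of $\partial_{t_j}$. The products of $E_\eps-\nabla^\perp\psi'$ with $\partial_{t_j}$ are therefore $\eps^2(l_j'\pm\eps m_j')$, with $l_j',m_j'$ smooth and even. The function
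\[
 \psi''=\tfrac12(t_1^2-\eps^2)(l_1't_1+\eps^2m_1')+\eps^2\sum_{j>1}(l_j'+m_j't_1)t_j
\]
vanishes on both sheets and has exactly these $t$-derivatives there. Multiply $\psi'+\psi''$ by a cutoff in $t$, independent of $\eps$, whose support avoids the other tori.
\end{proof}

The field $H-\nabla^\perp\phi_N$ along $Y_{\eps,\alpha}$ is symmetric. It is supported in the gluing annuli and the outer region. It is $O(\eps^2)$ by \eqref{eq:expansion}, because $Y_0$ is minimal and $U$ is a Jacobi field. Apply Lemma~\ref{lem:correct} to this field at $\alpha=\one$, divided by $\eps^2$, and put
\[
 \phi=\phi_N+\eps^2\psi_\eps .
\]
Then $\Sigma_\eps=\Sigma_{\eps,\one}$ is minimal for $e^\phi g_0$. For fixed $N$ we have $\phi\to\phi_N$ smoothly as $\eps\to0$. The function $\phi$ vanishes near the part of each neck where $|\omega|\le\delta/4$.

We make the choices in the lemma uniformly in $N$. On the outer region we use a fixed partition of unity and convergent frames. On the annuli we apply the construction before rescaling by $1/N$, one sheet at a time. There all data are smooth in $\kappa$, including at $\kappa=0$. Only the final cutoffs depend on the distance between the tori, and they equal one near the sheets being corrected.

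\section{Strict stability}\label{sec:stable}
In this section $Q$ is the form \eqref{eq:Q} of $\Sigma_\eps$. Limits are taken as $\eps\to0$ with $N$ and $\beta$ fixed. Constants may depend on $N$ and $\beta$ unless we say otherwise. We write $X$ for the limiting neck $X_{0,\one,\kappa}$, and for each of its $2N$ congruent copies.

\subsection{Limits of normal fields}
The surface $\Sigma_\eps$ is covered by $2N$ copies of $R_{\delta/4\eps}$ and by the part $|\omega|\ge\eps r_0$ of $\hat S$. These pieces overlap in conformal cylinders of length
\[
 L=\log\frac{\delta}{4\eps r_0}.
\]
Fix smooth area forms on $R$ and $\hat S$, and let $\mu$ be the sum of their restrictions to the pieces. Put $\|s\|^2=\int|\nabla s|^2dA+\int|s|^2d\mu$, where $\nabla$ is the flat connection.

\begin{lemma}\label{lem:limit}
We have $Q(s)\ge c\|s\|^2-C\int|s|^2d\mu$. Any family of normal fields $s_\eps$ with bounded norm has a subsequence converging weakly in $H^1_{\rm loc}$ to normal fields $s^0\in H^1(\hat S)$ and $s^1,\dots,s^{2N}\in H^1(R)$. No mass of $|s_\eps|^2\mu$ is lost in this limit, and
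\[
 \liminf Q(s_\eps)\ge Q_0(s^0)+\sum_jQ_X(s^j).
\]
\end{lemma}
\begin{proof}
On a cylinder with coordinate $t=\log(|w|/r_0)\in[0,L]$, the density of $\mu$ is comparable to $|w|^{-2}+|\omega|^2$, hence to $e^{-2t}+e^{-2(L-t)}$. Proposition~\ref{prop:match}(3) gives $|\II|^2dA\le C\,d\mu$ there. Off the cylinders, smooth convergence gives $(|\II|^2+|\Hess\phi|)\,dA\le C\,d\mu$. Since $|\nabla^\perp s|^2=|\nabla s|^2-|\langle\II,s\rangle|^2$, the first assertion follows.

Local compactness gives the limits away from the punctures and branch points. They have finite energy, so they extend in $H^1$. The integral of $|s|^2$ over the circle at height $t$ is at most $C(1+\min\{t,L-t\})\|s\|^2$. The $\mu$-mass in $T\le t\le L-T$ therefore tends to zero uniformly as $T\to\infty$. Thus the terms of order zero in $Q$ converge, and the Dirichlet term is lower semicontinuous.
\end{proof}

By Proposition~\ref{prop:criterion} and Lemma~\ref{lem:base}, the limiting form is nonnegative. Its kernel comes from translations of the necks and from changes of the amplitudes $\alpha_k$. We now compute $Q$ on these two kinds of fields.

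\subsection{Translations of the necks}
Let $\chi_j$ equal one on $R_{r_0}$ in the $j$th neck, equal $1-t/L$ on its eighteen cylinders, and vanish elsewhere.

\begin{lemma}\label{lem:translate}
There is $c_N>0$ such that, for small $\eps$, all $v\in\R^{39}$ and all normal fields $s$,
\[
 Q(\chi_jv^\perp)\ge\frac{c_N}{L}|v|^2,\qquad |Q(\chi_jv^\perp,s)|\le\frac CL|v|\,\|s\| .
\]
\end{lemma}
\begin{proof}
The metric is flat near the support of $\chi_j$, so $v^\perp$ is a Jacobi field there. Hence
\[
 Q(\chi_jv^\perp)=\int|d\chi_j|^2|v^\perp|^2,\qquad
 Q(\chi_jv^\perp,s)=\int d\chi_j\cdot\bigl(d\langle v^\perp,s\rangle-2\langle\nabla v^\perp,s\rangle\bigr).
\]
By symmetry it suffices to treat the neck at the origin. Let $v_k$ be the component of $v$ orthogonal to $P_k$. In the cylinder metric, Proposition~\ref{prop:match}(3) gives
\[
 |v^\perp-v_k|+|\nabla v^\perp|\le C|v|\bigl(e^{-t}+e^{-(L-t)}\bigr).
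\]
The first integral is thus $2\pi L^{-1}\sum_k|v_k|^2+O(L^{-2})|v|^2$. The sum is positive definite in $v$ by \eqref{eq:pin}. In the second integral, the first term is $L^{-1}$ times integrals over the circles $t=0$ and $t=L$. Both terms are bounded by $CL^{-1}|v|\|s\|$, by the circle estimate in the proof of Lemma~\ref{lem:limit}.
\end{proof}

\subsection{Changes of amplitude}
Let $\xi_k$ be the normal part of $\partial Y_{\eps,\alpha}/\partial\alpha_k$ at $\alpha=\one$. For $\mathbf t=(t_1,\dots,t_{18})$ put $\xi_{\mathbf t}=\eps^{-2}\sum_kt_k\xi_k$. By Proposition~\ref{prop:match} and \eqref{eq:expansion}, the fields $\xi_k/\eps$ are uniformly bounded. They converge to $U|_{\hat S_k}$ on $\hat S$ and to zero on the necks. The positive number
\[
 c_1=\min_k\int_{\hat S_k}\eta|U|^4\,dA
\]
does not depend on $N$, because $U=U_\infty$ on the support of $\eta$.

\begin{lemma}\label{lem:amplitude}
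We have $Q(\xi_{\mathbf t},\chi_jv^\perp)=0$ and $|Q(\xi_{\mathbf t},s)|\le C|\mathbf t|\|s\|$. There is $C_0$, independent of $N$ and $\beta$, such that
\[
 Q(\xi_{\mathbf t})\ge\bigl(8\beta c_1-C_0-o(1)\bigr)|\mathbf t|^2,\qquad
 |Q(\xi_{\mathbf t},s_\eps)|\le\bigl(C_0\,Q_0(s^0)^{1/2}+o(1)\bigr)|\mathbf t|
\]
for every sequence $s_\eps$ converging as in Lemma~\ref{lem:limit}.
\end{lemma}
\begin{proof}
Let $E_{\eps,\alpha}=H-\nabla^\perp\phi$ along $Y_{\eps,\alpha}$. The function $\phi$ does not depend on $\alpha$, and $E_{\eps,\one}=0$. Differentiating the first variation at $\alpha=\one$ gives
\begin{equation}\label{eq:pair}
 Q(\xi_k,s)=-\int\langle\partial_{\alpha_k}E,s\rangle e^\phi\,dA .
\end{equation}
The field $E$ is symmetric, is $O(\eps^2)$, and has compact support in $\Omega$. This proves the first two assertions.

The construction in Lemma~\ref{lem:correct} is linear. Hence $\psi=\psi^0+\beta\psi^1$ and $E=E^0+\beta E^1$, with all four terms independent of $\beta$, and $E^1=-\nabla^\perp(\eta|u|^4+\eps^2\psi^1_\eps)$. On $\hat S_k$,
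\[
 \nabla^\perp(\eta|u|^4)=4\eps^3\alpha_k^3\eta|U|^2U+O(\eps^4).
\]
Since $\psi^1_\eps$ is even in $\eps$, \eqref{eq:expansion} gives $\nabla^\perp\psi^1_\eps=f_0+\eps\alpha_kf_1+O(\eps^2)$, with $f_0,f_1$ independent of $\alpha$. The condition $E^1=0$ at $\alpha=\one$ determines both coefficients. We obtain
\[
 E^1=-4\eps^3(\alpha_k^3-\alpha_k)\eta|U|^2U+O(\eps^4)\qquad\text{on }\hat S_k .
\]
Write $U_k$ for $U|_{\hat S_k}$ extended by zero. At $\alpha=\one$ we therefore have
\begin{align*}
 \partial_{\alpha_k}E&=\eps^2E_k^{(2)}+\eps^3\bigl(E_k^{(3)}-8\beta\eta|U|^2U_k\bigr)+O(\eps^4),\\
 \partial_{\alpha_l}Y&=\eps U_l+\eps^2Y_l^{(2)}+O(\eps^3).
\end{align*}
The coefficients $E_k^{(2)},E_k^{(3)},Y_l^{(2)}$ are independent of $\beta$, and $E_k^{(2)}$ is even.

The field $\partial_{\alpha_k}E$ is normal, so we may use $\partial_{\alpha_l}Y$ in place of $\xi_l$ in \eqref{eq:pair}. The term of order $\eps^3$ is odd and integrates to zero. The density $e^\phi dA$ has no term of order $\eps$, because $Y_0$ is minimal and $U$ is normal. Thus
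\begin{gather}
 \eps^{-4}Q(\xi_k,\xi_l)\longrightarrow8\beta\delta_{kl}\int_{\hat S_k}\eta|U|^4
 -\int_\Omega\bigl(\langle E_k^{(3)},U_l\rangle+\langle E_k^{(2)},Y_l^{(2)}\rangle\bigr),\label{eq:diag}\\
 \eps^{-2}Q(\xi_k,s_\eps)\longrightarrow-\int_\Omega\langle E_k^{(2)},(s^0)^{\rm ev}\rangle .\label{eq:cross}
\end{gather}

It remains to bound these limits uniformly in $N$. On the outer region all the coefficients converge as $N\to\infty$. The gluing annuli lie in $|y|\le1/N$ and have total area $O(1/N)$. By scaling, on them
\[
 |E_k^{(2)}|+|E_k^{(3)}|\le CN,\qquad |U|+|Y_l^{(2)}|\le C/N,
\]
with $C$ independent of $N$. So the last integral in \eqref{eq:diag} is uniformly bounded. The trace inequality on a torus gives $N\int_{|y|\le1/N}|s|\le C\|s\|_{H^1}$, again uniformly. Hence \eqref{eq:cross} is bounded by a uniform multiple of $\|(s^0)^{\rm ev}\|_{H^1}$. Apply Lemma~\ref{lem:base}.
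\end{proof}

\subsection{Positivity of the second variation}
Fix $\beta$ by $8\beta c_1=C_0+2C_0^2+1$. This choice is independent of $N$.

\begin{proposition}\label{prop:stable}
For each large $N$, the surface $\Sigma_\eps$ is strictly stable for all sufficiently small $\eps>0$.
\end{proposition}
\begin{proof}
Otherwise there are $\eps\to0$ and nonzero normal fields $s$ with $Q(s)\le0$. By orthogonal projection in $L^2(\mu)$, write
\[
 s=\xi_{\mathbf t}+L^{1/2}\sum_j\chi_jv_j^\perp+s_\eps,
\]
where $s_\eps$ is orthogonal to every $\xi_k$ and every $\chi_jv^\perp$. Normalize so that
\begin{equation}\label{eq:normal}
 |\mathbf t|^2+\sum_j|v_j|^2+\int|s_\eps|^2d\mu=1 .
\end{equation}
The functions $\chi_j$ have disjoint supports. Lemmas~\ref{lem:translate} and~\ref{lem:amplitude} give
\[
 0\ge\bigl(2C_0^2+1-o(1)\bigr)|\mathbf t|^2+c_N\sum_j|v_j|^2+Q(s_\eps)+2Q(\xi_{\mathbf t},s_\eps)-CL^{-1/2}\|s_\eps\| .
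\]
The first assertions of Lemmas~\ref{lem:limit} and~\ref{lem:amplitude} now show that $\|s_\eps\|$ is bounded. Pass to a subsequence on which $\mathbf t$, the $v_j$ and $s_\eps$ converge. Since $2C_0|\mathbf t|Q_0(s^0)^{1/2}\le2C_0^2|\mathbf t|^2+\frac12Q_0(s^0)$, the limits satisfy
\[
 0\ge|\mathbf t|^2+c_N\sum_j|v_j|^2+\tfrac12Q_0(s^0)+\sum_jQ_X(s^j).
\]
Every term is nonnegative, so every term vanishes. By Lemma~\ref{lem:base}, $s^0$ is a combination of the fields $U|_{\hat S_k}$. By Proposition~\ref{prop:criterion}, each $s^j$ has the form $v^\perp$. The fields $\xi_k/\eps$ and $\chi_jv^\perp$ are uniformly bounded, and no mass is lost in the cylinders. The orthogonality conditions therefore pass to the limit, and give $s^0=0$ and $s^j=0$. This contradicts \eqref{eq:normal}.
\end{proof}

\section{Passage to a single metric}\label{sec:one}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
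Choose $N_i\to\infty$ sufficiently fast, and then choose $\eps_i$ sufficiently small. Proposition~\ref{prop:stable} gives functions $\phi^i$ on $M_0$ and closed connected orientable embedded surfaces $\Sigma_i'$, minimal and strictly stable for $e^{\phi^i}g_0$. We can arrange that
\[
 \|\phi^i-\phi_\infty\|_{C^i}\le e^{-i^2}
\]
and that $\Sigma_i'\to2\sum_kS_k$ as varifolds inside a fixed compact set. Their areas tend to $72\pi\ell$. By \eqref{eq:genus}, their genera are $72N_i+1$.

Let $t_i\in\R^{n-39}$ be points with $|t_i|=2^{-i}$. Choose a cutoff $\vartheta_0$ equal to one near zero and supported in the ball of radius $1/4$. On $M_0\times\R^{n-39}$ define
\[
 \phi=\phi_\infty+\sum_i\vartheta_0\bigl(2^i(t-t_i)\bigr)\bigl(\phi^i-\phi_\infty+e^{-i^2}|t-t_i|^2\bigr).
\]
The terms have disjoint supports. For $i\ge r$ the $i$th term has $C^r$ norm at most $C_r2^{ir}e^{-i^2}$, so $\phi$ is smooth.

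In the metric $e^\phi(g_0+|dt|^2)$, the surface $\Sigma_i=\Sigma_i'\times\{t_i\}$ is minimal. By \eqref{eq:Q} its second variation is the direct sum of that of $\Sigma_i'$ and the positive form $\int(|ds|^2+2e^{-i^2}|s|^2)e^\phi dA$ in the new directions. Thus $\Sigma_i$ is strictly stable. The limiting tori $S_k\times\{0\}$ are totally geodesic, because $d\phi$ vanishes along them.

Finally, $M_0\times\R^{n-39}$ is diffeomorphic to an open subset of $\R^n$, and hence to an open subset of any ball in $M$. The surfaces lie in a compact subset of it. A partition of unity joins the metric near this compact set to any given metric on $M$.
\end{proof}

\end{document}
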